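\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{corollary}[lem]{Corollary}
\numberwithin{equation}{section}
\parskip=\medskipamount
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}

\begin{document}
\title[Isospectral domains in three dimensions]
{\bf Compactness of isospectral domains and isopolar obstacles in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the smooth bounded domains in $\R^3$ with a given Neumann
spectrum form a precompact set in the $C^\infty$ topology. The same holds for
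the Dirichlet spectrum if no boundary component becomes small, in particular
if the boundary is connected. It also holds for connected obstacles with given
scattering resonances. As a consequence, these data determine the isotopy class
up to finitely many possibilities. The proof rests on a second order expansion
of spectral traces which requires only that the curvature of the boundary be
locally small in $L^2$.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the question whether a domain in $\R^3$ can
degenerate while its spectrum stays fixed. In two dimensions, such questions
are answered with the help of regularized determinants. If a neck of
circumference one in a closed surface is stretched to length $L$, the
determinant of the Laplacian behaves like $cLe^{-\pi L/3}$ \cite{BB}.
J.~M\"uller and W.~M\"uller \cite{MM} expressed $c$ by relative determinants
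and obtained formulas of this kind in all dimensions. A degeneration along
which the determinant tends to $0$ or $\infty$ cannot occur in an isospectral
set. Together with the heat invariants, this principle underlies the
compactness theorems of Osgood, Phillips and Sarnak for closed surfaces
\cite{OPS1} and, following Melrose \cite{Me1}, for plane domains \cite{OPS2}.
Hassell and Zelditch \cite{HZ} used relative determinants to treat plane
obstacles with a given scattering phase.

For closed three-manifolds, compactness was proved under additional hypotheses
in \cite{CY}, \cite{An}, \cite{BPP}, and recently in general by Li, Wu and Zhou
\cite{LWZ}. There the heat invariants bound the $L^2$-norm of the curvature,
which becomes small under magnification. For a domain in $\R^3$ the
corresponding quantity is the $L^2$-norm of the second fundamental form of the
boundary, and this norm is scale invariant. A bound on it allows arbitrarily
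small necks, handles and knots. It also allows different parts of the boundary
to approach each other. We are not aware of an earlier general compactness
theorem for isospectral Euclidean domains of dimension greater than two.

We now state the results. A \emph{domain} is a connected open set
$\Omega\subset\R^3$ whose closure is a smooth submanifold with compact nonempty
boundary $\Sigma=\partial\Omega$. It is either bounded or the exterior of an
obstacle. Let $\Delta\ge0$ be the Laplacian of $\Omega$ with Dirichlet or
Neumann boundary conditions. A sequence $\Omega_i$ \emph{converges smoothly} if
there are a manifold with boundary $M$ and diffeomorphisms
$\varphi_i\colon M\to\overline\Omega_i$, independent of $i$ outside a compact
set, which converge in $C^\infty$ to an immersion $\varphi\colon M\to\R^3$.
Then $\varphi$ is injective in the interior. As in the plane, the limit is
allowed to touch itself from the outside. Our main result is the following.

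\begin{theo}\label{th1}
Let $\Omega_i$ be a sequence of bounded domains in $\R^3$ which satisfies one
of the following conditions.
\begin{enumerate}
\item[(N)] The $\Omega_i$ have the same Neumann spectrum.
\item[(D)] The $\Omega_i$ have the same Dirichlet spectrum, and the areas of
the components of $\partial\Omega_i$ have a positive lower bound.
\end{enumerate}
Then, after translations, a subsequence converges smoothly.
\end{theo}

The limit $M$, with the induced flat metric, has the same spectrum as the
$\Omega_i$. The area of the boundary is a spectral invariant. So the second
condition in (D) is automatic if the boundaries are connected, whatever their
genus. For exterior domains the eigenvalues are replaced by the resonances,
i.e., the poles of the scattering matrix.

\begin{theo}\label{th2}
Let $\Omega_i\subset\R^3$ be exterior domains with connected boundaries.
Suppose that they have the same Dirichlet resonances, or the same Neumann
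resonances, counted with multiplicity. Then, after translations, a subsequence
converges smoothly.
\end{theo}

The proof applies equally to obstacles with the same scattering phase, which
gives the three-dimensional analogue of \cite{HZ}. That the round ball is
determined by its Dirichlet resonances was shown by Hassell and Zworski
\cite{HZw}.

\begin{corollary}\label{c1}
The bounded domains in $\R^3$ with a given Neumann spectrum fall into finitely
many isotopy classes. The same is true for domains with connected boundary and
given Dirichlet spectrum or given resonances. In particular, the spectrum of a
solid torus determines its knot type up to finitely many possibilities.
\end{corollary}

\noindent{\bf Remark.} We do not know whether the area condition in (D) can be
removed. A round cavity of any radius contributes $-1/48$ to the constant term
of the Dirichlet heat expansion, and our argument needs small pieces to
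contribute positively.

Let us describe the method. In place of the determinant we use a function
$\theta(r)$, obtained from a trace $\Tr F(r^2\Delta)$ by removing its three
divergent terms. It is a spectral invariant, and as $r\to0$ it tends to the
constant term $a_3$ of the heat expansion. In section 4 we write $\theta$ as an
integral over $\Sigma$ and expand the integrand to second order, assuming only
that the curvature is locally small in $L^2$.

This expansion is used twice. First, two nearly parallel sheets of the boundary
enclose short billiard trajectories, which contribute positively to $\theta$.
They play the role of the short closed geodesics which have to be excluded in
\cite{An}, \cite{LWZ}. In this way we rule out thin layers in section 5.
Second, suppose that curvature concentrates. As in analytic surgery, the domain
then splits into a regular part and finitely many noncompact model pieces. The
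pieces of the smallest size contribute positively to $a_3$. In section 6 we
show that $\theta(r)$ does not see them if $r$ is somewhat larger than their
size. This contradicts $\theta(r)\to a_3$. The idea that the remainder of a
trace expansion measures regularity appears, for potentials, in the work of
Smith and Zworski \cite{SmZ}.

\section{Leading terms of the heat coefficients}

Let $\nu$ be the inward unit normal of $\Sigma$, let $A$ be the second
fundamental form, and put $H=\tr A$, $K=\det A$. We call
$$E(x,r)=\int_{\Sigma\cap B(x,r)}|A|^2$$
the \emph{energy} in $B(x,r)$. For exterior domains, $\Tr f(\Delta)$ means the
relative trace $\Tr(f(\Delta)\oplus0-f(\Delta_{\R^3}))$. As $t\to0$ we have
$$\Tr e^{-t\Delta}\sim\sum_{k\ge0}a_kt^{(k-3)/2}.$$
For $k\ge1$, $a_k$ is the integral over $\Sigma$ of a universal combination of
complete contractions of tensors $\nabla^{j_1}A\otimes\dots\otimes\nabla^{j_p}A$
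with $p+\sum j_l=k-1$. The same formulas hold for compact flat manifolds with
boundary. By \cite{BG}, $a_1=\mp|\Sigma|/16\pi$ and
\begin{equation}\label{2.1}
a_3=\int_\Sigma\bigl(a(A)-\beta K\bigr),
\end{equation}
where
\begin{align*}
a(A)&=\frac{3|A|^2}{1536\pi},&\beta&=\frac{14}{1536\pi}&&\text{(Dirichlet)},\\
a(A)&=\frac{13H^2+2|A|^2}{1536\pi},&\beta&=0&&\text{(Neumann)}.
\end{align*}
In both cases the quadratic form $a$ is positive definite.

For exterior domains, the Poisson formula \cite{Me2}, \cite{SZ} states that
$2\Tr\cos(t\sqrt\Delta)=\sum_je^{-i\lambda_j|t|}$ as distributions on
$\R-\{0\}$, where $\lambda_j$ runs over the resonances. So the wave traces of
two domains with the same resonances differ by a finite sum of even derivatives
of the $\delta$-function. Their heat traces differ by a combination of the
powers $t^{-j-1/2}$, $j\ge0$.

It follows that under the hypotheses of either theorem, $|\Sigma_i|$ and the
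coefficients $a_k$, $k\ge3$, do not depend on $i$. In the Dirichlet case the
number of components of $\Sigma_i$ is bounded, so that $\int K$ is bounded
above by Gauss--Bonnet. Hence (\ref{2.1}) gives in all cases
\begin{equation}\label{2.2}
\int_\Sigma|A|^2\le\Lambda
\end{equation}
with $\Lambda$ independent of $i$. From now on we assume (\ref{2.2}), and
constants may depend on $\Lambda$. By Simon's monotonicity formula
\cite[\S1]{Si} and Fubini's theorem we have, for all $x$ and $r$,
\begin{equation}\label{2.3}
|\Sigma\cap B(x,r)|\le Cr^2,\qquad\int_\Sigma E(y,r)\,dy\le Cr^2.
\end{equation}

The next lemma is the analogue of Melrose's result \cite{Me1} for plane
domains. The second variations in its proof are also familiar from the theory
of the Casimir effect \cite{EHGK}.

\begin{lem}\label{l2.1}
For $m\ge3$ we have
$a_{2m-1}=c_m\int_\Sigma|\nabla^{m-2}A|^2+\dots$, where $c_m\ne0$ and the
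omitted terms contain at least four factors.
\end{lem}

\begin{proof}
A complete contraction has an even number of indices. Hence each term has an
even number of derivatives and an even number of factors. By the equations of
Codazzi and Gauss, $\nabla^jA$ is totally symmetric up to cubic terms. So
integration by parts reduces each quadratic term to
$\pm\int|\nabla^{m-2}A|^2$, up to terms with at least four factors.

To compute $c_m$, let $\T^2$ be a flat torus and let $h$ be a multiple of
$\cos\langle\xi,y\rangle$, $\xi\neq0$, with $\|h\|_2=1$. For the domain
$\{\eps h(y)<z<1\}\subset\T^2\times\R$, the coefficient of $\eps^2$ in
$a_{2m-1}$ is $c_m|\xi|^{2m}$. Let $\mu>0$, let $R_\eps$ be the
Dirichlet-to-Neumann operator of $\Delta+\mu$ on the lower boundary, and put
$P\phi=-\dive(h\nabla\phi)+\mu h\phi$. We write $\equiv$ for equalities which
hold after $N$ differentiations in $\mu$ under the trace, where $N$ is large.

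Let $\lambda_j,\phi_j$ be the eigenvalues and eigenfunctions. In the Dirichlet
and the Neumann case, respectively, Hadamard's formula and the spectral theorem
give
\begin{align*}
\partial_\eps\lambda_j&=\int h|\partial_\nu\phi_j|^2dy,&
R_\eps&\equiv-\sum_j\frac{\partial_\nu\phi_j\otimes\partial_\nu\phi_j}
{\lambda_j+\mu},\\
\partial_\eps\lambda_j&=-\int h\bigl(|\nabla_\Sigma\phi_j|^2
-\lambda_j\phi_j^2\bigr)dy,&
R_\eps^{-1}&=\sum_j\frac{\phi_j\otimes\phi_j}{\lambda_j+\mu}.
\end{align*}
The metric of the boundary is $dy^2+O(\eps^2)$. So up to $O(\eps^2)$ we get
$\partial_\eps\log\det(\Delta+\mu)\equiv-\Tr(hR_\eps)$, resp.\
$-\Tr(PR_\eps^{-1})$. Differentiating the boundary value problem gives
$\partial_\eps R_\eps|_{\eps=0}=R_0hR_0-P$. Since $hP$ is a polynomial in
$\mu$, it follows that at $\eps=0$
\begin{equation}\label{2.4}
-\partial_\eps^2\log\det(\Delta+\mu)\equiv\Tr(hR_0hR_0),\quad\text{resp.}\quad
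\Tr(PR_0^{-1}PR_0^{-1}).
\end{equation}

Put $x=|p|^2+\mu$ and $x'=|p+\xi|^2+\mu$. Up to $O(\mu^{-\infty})$ we may
replace $R_0$ by the multiplier $\sqrt x$, and sums over the dual lattice by
integrals. The traces in (\ref{2.4}) become the integrals of $\sqrt{xx'}$ and
of $(x+x'-|\xi|^2)^2/(4\sqrt{xx'})$ against $(2\pi)^{-2}dp$. For large $\mu$,
$$\int(-\partial_\mu)^N(x^{-s}x'^{-s'})\frac{dp}{(2\pi)^2}=\frac1{4\pi}
\sum_{m\ge0}\gamma_m(s,s')(-|\xi|^2)^m\int_0^\infty t^{N+s+s'+m-2}e^{-t\mu}dt,$$
where $\gamma_m(s,s')=(s)_m(s')_m/\bigl(m!\,\Gamma(s+s'+2m)\bigr)$. For
$s,s'>0$ this follows from $\Gamma(s)x^{-s}=\int t^{s-1}e^{-tx}dt$, and for
$s+s'+N>1$ by analytic continuation. On the other hand,
$$-(-\partial_\mu)^N\log\det(\Delta+\mu)=\int_0^\infty t^{N-1}e^{-t\mu}
\Tr e^{-t\Delta}\,dt.$$
Hence $(-1)^m8\pi c_m$ equals $d_m:=\gamma_m(-\frac12,-\frac12)>0$ in the
Dirichlet case. In the Neumann case it equals
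$$\tfrac12\gamma_m(-\tfrac32,\tfrac12)+\tfrac12d_m
+\gamma_{m-1}(-\tfrac12,\tfrac12)+\tfrac14\gamma_{m-2}(\tfrac12,\tfrac12)
=(4m^2-6m+1)d_m>0.$$
(For $m=2$ one recovers the values $3/1536\pi$ and $15/1536\pi$ given by
(\ref{2.1}).)
\end{proof}

\begin{prop}\label{p2.2}
There is a universal constant $0<\eps_*<1$ with the following property. If
$E(x,1)\le\eps_*$ for all $x\in\R^3$, then each $\|\nabla^jA\|_\infty$ is
bounded in terms of $\Lambda$ and upper bounds for the $|a_k|$, $k\ge5$.
\end{prop}

\begin{proof}
We apply the Michael--Simon inequality
$\|u\|_2\le C(\|\nabla u\|_1+\|Hu\|_1)$ \cite{MS} to $u=\psi^2|A|^2$, where
$\psi$ runs over cut-off functions for a covering of $\R^3$ by unit balls.
Summation gives
$$\|A\|_4^4\le C\eps_*\bigl(\|\nabla A\|_2^2+\|A\|_4^4+\Lambda\bigr)$$
with a universal constant $C$. For small $\eps_*$, Lemma \ref{l2.1} with $m=3$
therefore bounds $\|\nabla A\|_2$ and $\|A\|_4$.

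Consider a term with $p$ factors and $2l$ derivatives. After integration by
parts, no factor carries more than $l$ derivatives. By H\"older's inequality
and the interpolation inequality
$\int|\nabla^jA|^{2l/j}\le C\|A\|_\infty^{2l/j-2}\int|\nabla^lA|^2$
\cite[\S12]{Ha}, its integral is at most
$C\|A\|_\infty^{p-2}\|\nabla^lA\|_2^2$. Taking $m=4$ and using
$\|A\|_6^6\le\|A\|_\infty^2\|A\|_4^4$, we get
$\|\nabla^2A\|_2^2\le C(1+\|A\|_\infty^2)$. By \cite[Lemma 2.8]{KS}, every
tensor $\phi$ on $\Sigma$ satisfies
\begin{equation}\label{2.5}
\|\phi\|_\infty^4\le C\|\phi\|_2^2\bigl(\|\nabla^2\phi\|_2^2
+\|H^2\phi\|_2^2\bigr).
\end{equation}
Thus $\|A\|_\infty^4\le C(1+\|A\|_\infty^2)$, and $A$ is bounded. The omitted
terms in Lemma \ref{l2.1} have $l\le m-3$. So all $\|\nabla^jA\|_2$ are bounded
by induction, and (\ref{2.5}) completes the proof.
\end{proof}

\section{Boundaries with small energy}

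Let $D_r\subset\R^2$ be the disc of radius $r$. A \emph{$\delta$-chart of
radius $r$} at $y_0\in\Sigma$ is a smooth map $f\colon D_{2r}\to\Sigma$ with
$f(0)=y_0$, such that $(\partial_1f,\partial_2f,\nu)$ is positively oriented,
the induced metric has the form $e^{2v}dy^2$, and
\begin{equation}\label{3.1}
\|v\|_\infty+\|\nabla v\|_2\le\delta^2,\qquad\|\nabla^2f\|_2\le\delta.
\end{equation}
These conditions are preserved by rescaling and by restriction to smaller
discs. The number $\delta$ will always be small. The following lemma is a
version of the theorems of Toro \cite{To} and of S.~M\"uller and \v Sver\'ak
\cite{MSv}.

\begin{lem}\label{l3.1}
If $E(y_0,10r)$ is sufficiently small, there is a $\delta$-chart of radius $r$
at $y_0$ with $\delta^2=CE(y_0,10r)$.
\end{lem}

\begin{proof}
By (\ref{2.3}) and Simon's decomposition lemma \cite[Lemma 2.1]{Si}, there is
$s\in(5r/2,5r)$ such that the component of $y_0$ in
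$\Sigma\cap\overline B(y_0,s)$ is a smooth disc. By \cite[Lemma 5.1.4]{He} this
disc carries an orthonormal frame $X_1,X_2$ with
$\int|dX_j|^2\le C\int|A|^2$. We have $K\,d\mathrm{vol}=dX_1\wedge dX_2$. Solve
$-\dive\nabla v=K$ with zero boundary values. Wente's inequality
\cite[Theorem 3.1.2]{He} gives $\|v\|_\infty+\|\nabla v\|_2\le C\int|A|^2$. The
metric $e^{-2v}g_\Sigma$ is flat, and in this metric the boundary of the disc
has distance greater than $2r$ from $y_0$. Let $f$ be its exponential map at
$y_0$. Then $|\nabla^2f|\le C(|A|+|\nabla v|)$, and the lemma follows.
\end{proof}

Next we extend a chart to a neighborhood of the surface, in the manner of
Beurling and Ahlfors. Fix a radial mollifier supported in $D_1$, and write
$\phi_z$ for the mollification of a function $\phi$ at scale $|z|$. On
$D_r\times(-r,r)$ put
$$\Psi(y,z)=f_z(y)+z\,(\nu\circ f)_z(y).$$
The matrix $J=(\partial_1f,\partial_2f,\nu)$ lies within $O(\delta^2)$ of
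$\mathrm{SO}(3)$, and $\|\nabla J\|_2\le C\delta$. By the Poincar\'e
inequality, its mean oscillation on every disc is $O(\delta)$. Therefore
\begin{equation}\label{3.2}
|\nabla\Psi-J_z|+|\nabla\Psi^t\nabla\Psi-\Id|+|z|\,|\nabla^2\Psi|\le C\delta.
\end{equation}
Since $|J_z-J_{z'}|\le C\delta\,\bigl|\log|z/z'|\bigr|$, the oscillation of
$\nabla\Psi$ on every ball is $O(\delta)$ in the $L^4$-mean. By Morrey's
inequality, $\Psi$ is a $(1+C\delta)$-bi-Lipschitz embedding. The same argument
applies to $f$.

We call the chart \emph{free} if $\Psi(D_r\times(0,r))\subset\Omega$. Let
$d_\Omega$ and $d_\Sigma$ denote the path distances in $\overline\Omega$ and in
$\Sigma$. For a free chart, $\Psi(D_r\times[0,r))$ contains the
$d_\Omega$-ball of radius $0.9r$ around $y_0$.

After a rigid motion we can assume that the chart is \emph{normalized}: we have
$f(0)=0$, the mean of $\nabla f_3$ vanishes, and the mean of
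$\nabla(f_1,f_2)$ is symmetric and positive definite. If $r=10$, then
$u=\Psi-\Id$ satisfies
\begin{equation}\label{3.3}
\|u\|_\infty+\|u(\cdot,0)\|_{H^2}\le C\delta,\qquad
|\nabla u|\le C\delta\bigl(1+\bigl|\log|z|\bigr|\bigr).
\end{equation}

\begin{lem}\label{l3.2}
Let $\Omega_i$ be domains whose energy in every compact subset of $\R^3-\{0\}$
tends to zero. After passing to a subsequence, there are finitely many parallel
planes with the following property. Locally in $\R^3-\{0\}$, $\Sigma_i$ is a
disjoint union of boundedly many sheets, each given by $\delta_i$-charts,
$\delta_i\to0$, which converge to a flat disc in one of these planes. If the
energy also tends to zero near $0$, this holds on all of $\R^3$, with charts of
any fixed radius.
\end{lem}

\begin{proof}
The local description follows from Lemma \ref{l3.1}, (\ref{3.3}) and
(\ref{2.3}). The radius of the charts at $y$ can be taken proportional to
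$|y|$. So each limiting disc continues to a whole plane, possibly punctured at
$0$. By (\ref{2.3}) there are only finitely many planes. A sheet separates the
image of its map $\Psi$. If two planes were not parallel, two sheets with
different limits would therefore intersect, which is impossible because
$\Sigma_i$ is embedded.
\end{proof}

We call this situation a \emph{flat limit}. The sheets are ordered by
separation, and the regions between them belong alternately to $\Omega_i$ and
to its complement. A region of $\Omega_i$ between two consecutive sheets is
called a \emph{layer}. Its \emph{width} $w\ge0$ is the distance between the two
limiting planes. A layer continues along these planes over arbitrarily large
distances as $i\to\infty$.

\section{Expansion of the trace density}

Fix a radial function $\Phi\ge0$ in $C_c^\infty(B(0,1))$ with $\int\Phi=1$ and
$\widehat\Phi\ge0$. We also regard $\Phi$ as an even function on $\R$. Define
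$F\ge0$ by $F(|\xi|^2)=\widehat\Phi(\xi)$, and let $\rho(x)\ge0$ be the value
of the kernel of $F(\Delta)$ at $(x,x)$. The Fourier transform of
$s\mapsto F(s^2)$ is supported in $[-1,1]$. By finite propagation speed,
$\rho(x)$ depends only on the $d_\Omega$-ball of radius $1$ around $x$. In
particular $\rho(x)=\Phi(0)$ if $\dist(x,\Sigma)>1$.

We distribute $\rho-\Phi(0)$ over the boundary. Let $\omega\ge0$ be smooth,
with $\omega=1$ on $[0,2]$ and $\omega=0$ on $[3,\infty)$. For $x\in\Omega$ and
$y\in\Sigma$ put $\omega(x,y)=\omega(|x-y|)$ if $d_\Omega(x,y)<4$, and
$\omega(x,y)=0$ otherwise. With the convention $0/0=0$, set
\begin{equation}\label{4.1}
p(x,y)=\frac{\omega(x,y)}{\int_\Sigma\omega(x,y')\,dy'},\qquad
b(y)=\int_\Omega\bigl(\rho(x)-\Phi(0)\bigr)p(x,y)\,dx.
\end{equation}
Then $\int_\Sigma b=\int_\Omega(\rho-\Phi(0))$. For a half-space, $b$ is the
constant $b_0=\mp\frac12\int_0^\infty\Phi(t)dt$. For the slab $0<z<w$, the
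method of images gives $\rho=\sum_{m\in\mathbb Z}(\Phi(2mw)\mp\Phi(2z+2mw))$.
By symmetry, on both faces of the slab we have
\begin{equation}\label{4.2}
b=b_0+\sigma(w),\qquad\sigma(w)=w\sum_{m\ge1}\Phi(2mw)\ge0.
\end{equation}
Note that $\sigma(w)$ has a positive limit as $w\to0$.

To expand $b$ we need to perturb the metric in $L^\infty$.

\begin{lem}\label{l4.1}
Let $X=\T^2\times[0,w]$. For a measurable metric $g=\Id+\gamma$ on $X$ and a
bounded function $\chi$, put $\tau(\gamma,\chi)=\Tr(\chi F(\Delta_g))$. Then
$\tau$ is smooth on $L^\infty\times L^\infty$ near $\gamma=0$. For fixed
$\chi$, the linear and the quadratic term $\tau_1,\tau_2$ of its Taylor series
at $\gamma=0$ have the following properties.
\begin{enumerate}
\item $|\tau_1(\gamma)|\le C\|\gamma\|_2\|\chi\|_\infty$.
\item If $\gamma_i\to\gamma$ boundedly and almost everywhere, then
$\tau_2(\gamma_i)\to\tau_2(\gamma)$.
\end{enumerate}
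\end{lem}

\begin{proof}
Let $V$ be $H^1_0(X)$ or $H^1(X)$. The inclusion $\iota\colon V\to L^2(X)$
belongs to the Schatten class of order $4$. Let $m=\sqrt{\det g}$, and let
$L_g\colon V\to V^*$ be defined by the form $\int(|du|_g^2+u^2)m\,dx$.
Conjugation by $m^{1/2}$ transforms $(1+\Delta_g)^{-1}$ into the selfadjoint
operator
$$S_g=m^{1/2}\iota L_g^{-1}\iota^*m^{1/2}$$
on $L^2(X,dx)$. It depends analytically on $\gamma\in L^\infty$ in the
Hilbert--Schmidt norm. Since $F$ decays rapidly with all derivatives, we have
$F(1/s-1)=s^8G(s)$ on $(0,1]$ with $G\in C_c^\infty(\R)$. Thus
$$\tau=\Tr\bigl(\chi S_g^4G(S_g)S_g^4\bigr),\qquad
G(S_g)=\frac1{2\pi}\int\widehat G(t)e^{itS_g}dt,$$
and smoothness follows from Duhamel's formula.

At $\gamma=0$ the derivative of $S_g$ is
$$\dot S=\tfrac12(\dot mS+S\dot m)-S\dot mS-(\nabla S)^*\dot\alpha\,\nabla S,$$
where $\dot m$ and $\dot\alpha$ are pointwise linear in $\gamma$. The operator
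$S^2$ maps $L^2$ to $C^1$. Hence $\dot SS^2$ and its adjoint have norm at most
$C\|\gamma\|_2$. Each term of $\tau_1$ contains one of these two operators
together with a trace class factor $S^4$. This proves (1).

In (2), the multiplication operators which occur and their adjoints converge
strongly. Because of the factors $\iota$ and $\iota^*$, the first and second
derivatives of $S_g$ in the directions $\gamma_i$ then converge in the
Hilbert--Schmidt norm. This implies (2).
\end{proof}

Suppose that $\Psi=\Id+u$ maps $D_{10}\times[0,10)$ diffeomorphically onto an
open subset of $\overline\Omega$. Assume that $u$ and
$\gamma=\nabla\Psi^t\nabla\Psi-\Id$ are uniformly small, and let $1+j$ be the
area density of $\Psi(\cdot,0)$. Regard the cylinder as a subset of a large
$X$, and cut off $\gamma$ outside $D_9\times[0,9]$. By finite propagation
speed,
$$b(\Psi(0))=\B(\gamma,u,j):=\tau(\gamma,\chi)-\Phi(0)\int\chi\sqrt{\det g}\,dx,$$
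where
$$\chi(x)=\frac{1_{\{z\le3/2\}}\;\omega(|\Psi(x)-\Psi(0)|)}
{\int_{D_{10}}\omega(|\Psi(x)-\Psi(y,0)|)(1+j(y))\,dy}.$$
We treat $(\gamma,u,j)\in L^\infty\times C^0\times L^1$ as independent
variables. Since $\chi\in L^\infty$ is a smooth function of $(u,j)$, Lemma
\ref{l4.1} gives a Taylor expansion
\begin{equation}\label{4.3}
\B=b_0+\B_1+\B_2+O\bigl(\|(\gamma,u,j)\|^3\bigr).
\end{equation}
The linear term $\B_1$ is continuous on $L^2\times C^0\times L^1$. The
quadratic term $\B_2$ is continuous if the first variable converges boundedly
almost everywhere and the other two converge in norm.

The first variation of $b$ along a smooth vector field $u=(u',u_3)$ is
\begin{equation}\label{4.4}
\B_1(\nabla u+\nabla u^t,\,u,\,\dive_yu'|_{z=0}).
\end{equation}
It vanishes if $u$ is tangent to $\{z=0\}$, because the flow of $u$ then
preserves the half-space. So (\ref{4.4}) is a linear functional $\ell(h)$ of
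$h=u_3(\cdot,0)$. It is rotation invariant and vanishes on constants. Taking
$u=(0,0,h(y))$, we see that $|\ell(h)|\le C\|\nabla h\|_{L^4(D_{10})}$. Hence
$\ell(h)$ is the pairing of $\nabla h$ with a radial vector field in
$L^{4/3}(D_{10})$. Writing this field as a gradient, we obtain
$$\ell(h)=\int k(|y|)\tr\nabla^2h\,dy,$$
where $k(|y|)\in W^{1,4/3}(\R^2)$ is supported in $\overline D_{10}$. By the
Sobolev inequality, the decreasing majorant $k^*(s)=\int_s^\infty|k'|$ of $|k|$
belongs to $L^4(\R^2)$. Put $b_1=\int k(|y|)dy$.

We now remove the linear term by an intrinsic expression. For $y,y'\in\Sigma$
set
$$\varpi(y,y')=\frac{\omega(d_\Sigma(y,y'))}
{\int_\Sigma\omega(d_\Sigma(y'',y'))\,dy''},$$
and let $\varpi_0(y)=\varpi(0,y)$ be the corresponding function on $\R^2$.
Define
\begin{gather*}
\widetilde H(y)=\int_\Sigma k(d_\Sigma(y,y'))H(y')\,dy',\qquad
\widetilde K(y)=\int_\Sigma\varpi(y,y')K(y')\,dy',\\
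e=b-b_0-\widetilde H+\beta\widetilde K,\qquad
\theta=\int_\Sigma(b-b_0-b_1H).
\end{gather*}
Let $\theta(r)$ be the number $\theta$ for the domain $r^{-1}\Omega$. Let
$e_r(y)$ be $r^{-2}$ times the value at $y/r$ of the function $e$ for
$r^{-1}\Omega$.

\begin{lem}\label{l4.2}
We have $|\widetilde H(y)|^2\le CE(y,10)$ and
\begin{equation}\label{4.5}
\Bigl|\theta(r)+\beta\int_\Sigma K-\int_\Sigma e_r\Bigr|\le\frac Cr
\int_\Sigma|H(y)|\,E(y,100r)\,dy\le C'.
\end{equation}
\end{lem}

\begin{proof}
We may assume that $r=1$. Since $|k(d_\Sigma(y,y'))|\le k^*(|y-y'|)$, it
follows from (\ref{2.3}) that $k(d_\Sigma(y,\cdot))$ is bounded in $L^1$ and in
$L^2$. This gives the first claim. In a $\delta$-chart of radius $10$, the
function $d(y)=d_\Sigma(f(0),f(y))$ equals $(1+O(\delta^2))|y|$. By Minkowski's
inequality and by dominated convergence,
\begin{equation}\label{4.6}
\|k(d)-k(|\cdot|)\|_{4/3}=O(\delta^2),\qquad\|k(d)-k(|\cdot|)\|_4=o(1)
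\end{equation}
as $\delta\to0$. Hence
$|\int k(d_\Sigma(y,y'))dy-b_1|\le CE(y',100)$ if this energy is small.
Otherwise the same inequality follows from the $L^1$-bound. Since
$\int\widetilde K=\int K$, Fubini's theorem gives the first inequality in
(\ref{4.5}). The second follows from (\ref{2.3}) and Cauchy--Schwarz.
\end{proof}

Let $\mathcal H$ be the Hilbert space of $L^2$-functions on $D_{20}$ with
values in the symmetric $2\times2$-matrices. The main result of this section is
the following expansion.

\begin{prop}\label{p4.3}
There is a quadratic form $q$ on $\mathcal H$, given by a compact operator,
with the following property. Let $f_i$ be free $\delta_i$-charts of radius $10$
at points $y_i\in\partial\Omega_i$, with $\delta_i\to0$. Suppose that in these
charts $A_i/\delta_i$ converges weakly in $\mathcal H$ to $S$. Then
$e(y_i)/\delta_i^2\to q(S)$. In particular,
\begin{equation}\label{4.7}
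|e(y)|\le C\delta^2
\end{equation}
whenever there is a free $\delta$-chart of radius $10$ at $y$ and $\delta$ is
small.
\end{prop}

\begin{proof}
Normalize the charts and write $\Psi_i=\Id+u_i$. After passing to a
subsequence, $(f_i-\Id)/\delta_i$ converges to some $(h',h)$, weakly in
$H^2(D_{20})$ and strongly in $W^{1,s}$ for all $s<\infty$. By (\ref{3.1}), the
symmetric part of $\nabla h'$ vanishes. So the normalization implies that
$h'=0$, $h(0)=0$ and $\int\nabla h=0$. Moreover $S=\nabla^2h$, so that $S$
determines $h$.

Let $\nu_0=(0,0,1)$. Since $(\nu_i-\nu_0)/\delta_i\to(-\nabla h,0)$, the maps
$u_i/\delta_i$ converge uniformly to
$$U=(-z\nabla_yh_z,\ h_z).$$
Their gradients converge pointwise for $z>0$, and in $L^4$ by (\ref{3.3}). We
have
\begin{align*}
\gamma_i&=\nabla u_i+\nabla u_i^t+\nabla u_i^t\nabla u_i,\\
j_i&=\dive_yu_i'+\det\nabla_yu_i'+\tfrac12|\nabla_yu_{i,3}|^2
+O(|\nabla_yu_i|^3)\quad\text{on }z=0.
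\end{align*}
By (\ref{3.2}), $\gamma_i/\delta_i$ is uniformly bounded, although
$\nabla u_i/\delta_i$ need not be. By (\ref{3.1}), $j_i=O(\delta_i^2)$. Now
(\ref{4.3}) and the continuity properties of $\B_1$ and $\B_2$ give
$$b(y_i)=b_0+\ell(f_{i,3})+\delta_i^2\bigl(q_0(h)+o(1)\bigr),$$
where
$$q_0(h)=\B_1\bigl(\nabla U^t\nabla U,0,\tfrac12|\nabla h|^2\bigr)
+\B_2(\nabla U+\nabla U^t,U,0).$$

Next consider $\widetilde H$. In a conformal chart we have
$\tr\nabla^2f_3=e^{2v}H\nu_3$, and $1-\nu_3=|\nu-\nu_0|^2/2$. Therefore
$$|\widetilde H(y_i)-\ell(f_{i,3})|\le C\|H\|_2\bigl(\|k(d)-k(|\cdot|)\|_2
+\|k\|_4\|\nu-\nu_0\|_8^2\bigr).$$
By (\ref{4.6}) and the inequality $\|\phi\|_2^2\le\|\phi\|_{4/3}\|\phi\|_4$,
the right hand side is $o(\delta_i^2)$.

Finally, $K\,d\mathrm{vol}=dX_1\wedge dX_2$ for the frame
$X_l=e^{-v}\partial_lf_i$, and $dX_l/\delta_i$ converges weakly in $L^2$ to
$(0,0,d\partial_lh)$. By the weak continuity of Jacobians,
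$\delta_i^{-2}K\,d\mathrm{vol}\to\det\nabla^2h\,dy$ as distributions. These
measures have bounded mass, so
$\widetilde K(y_i)/\delta_i^2\to\int\varpi_0\det\nabla^2h$. Thus the claimed
limit holds with
$$q(\nabla^2h)=q_0(h)+\beta\int\varpi_0\det\nabla^2h.$$

This formula makes sense for every normalized $h\in H^2(D_{20})$. Indeed, $U$
satisfies (\ref{3.3}) with $\delta=\|\nabla^2h\|_2$. The entries of
$\nabla U+\nabla U^t$ are multiples of $z\nabla_y^2h_z$,
$z\partial_z\nabla_yh_z$ and $\partial_zh_z$, which are bounded by
$C\|\nabla^2h\|_2$. The continuity properties used above show that $q$ is
weakly sequentially continuous on the closed subspace of Hessians in
$\mathcal H$. So it is given there by a compact operator, which we extend by
zero on the orthogonal complement. The bound (\ref{4.7}) follows by
contradiction, using weak compactness.
\end{proof}

\begin{corollary}\label{c4.4}
For constant matrices $S$ we have $q(S)=a(S)$. For every domain,
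$\theta(r)\to a_3$ as $r\to0$. Under the hypotheses of Theorem \ref{th1} or
Theorem \ref{th2}, the function $\theta(r)$ is the same for all $\Omega_i$.
\end{corollary}

\begin{proof}
Fix $\Omega$. For small $r$, the domain $r^{-1}\Omega$ has free $Cr$-charts of
radius $10$ at all boundary points. By Proposition \ref{p4.3}, $e_r(y)$
converges boundedly to $q(A(y))$, computed in any oriented orthonormal frame.
In particular, $q(A)$ is a linear combination of $H^2$ and $K$. By
(\ref{4.5}), $\theta(r)$ tends to $\theta_0=\int(q(A)-\beta K)$.

By construction, $\Tr F(r^2\Delta)-\theta(r)$ is a linear combination of
$r^{-3}$, $r^{-2}$ and $r^{-1}$. Suppose that $\Omega$ is bounded. Let $\zeta$
be the zeta function of $\Delta$ and let $n_0=\dim\ker\Delta$. For $s>3/2$,
$$2\int_0^\infty\bigl(\Tr F(r^2\Delta)-n_0\bigr)r^{2s-1}dr
=\zeta(s)\int_0^\infty F(t)t^{s-1}dt.$$
Continue both sides to $\operatorname{Re}s>0$, multiply by $s$ and let
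$s\to0+$. Since $F(0)=1$, we get $\theta_0=\zeta(0)+n_0=a_3$. The functionals
$\int H^2$ and $\int K$ are linearly independent on bounded domains. So
(\ref{2.1}) gives $q=a$ on constants, and then $\theta_0=a_3$ for exterior
domains as well.

The traces $\Tr F(r^2\Delta)$ of two of the $\Omega_i$ agree or, by the Poisson
formula, differ by a combination of negative powers of $r$. The same then holds
for their functions $\theta(r)$. These are bounded as $r\to0$, and hence they
are equal.
\end{proof}

We need to compare $e_r$ with $a(A)$ when $A$ oscillates. For this purpose we
average over many scales. Put
$$\bar e_n=\frac1n\sum_{n<l\le2n}e_{2^{-l}}.$$

\begin{prop}\label{p4.5}
For every $\eta>0$ there exist $n$ and $\delta_0>0$ with the following
property. If there is a free $\delta$-chart of radius $10$ at $y_0$ and
$\delta\le\delta_0$, then
$$\int_\Sigma\varpi(y_0,y)\bigl(\bar e_n(y)-a(A(y))\bigr)\,dy\le\eta\delta^2.$$
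\end{prop}

\begin{proof}
We first claim that for $S\in\mathcal H$, extended by zero to $\R^2$,
\begin{equation}\label{4.8}
\frac1n\sum_{n<l\le2n}\int\varpi_0(y)\,q\bigl(S(y+2^{-l}\cdot)\bigr)dy\le
\int\varpi_0\,a(S)+\eta_n\|S\|_2^2,
\end{equation}
where $\eta_n\to0$ is independent of $S$. Put $S'=\sqrt{\varpi_0}\,S$. The
function $\sqrt{\varpi_0}$ is Lipschitz. So up to $O(r)\|S\|_2^2$, the integral
with $r=2^{-l}$ on the left equals
$$\int q\bigl(S'(y+r\cdot)\bigr)dy=\frac1{(2\pi)^2}\int
q_{r\xi}\bigl(\widehat{S'}(\xi)\bigr)d\xi.$$
Here we used Plancherel's theorem, and $q_\xi$ is the Hermitian form
$Z\mapsto q(e^{i\langle\xi,\cdot\rangle}Z)$ on complex symmetric matrices. It
is bounded and continuous in $\xi$. At $\xi=0$ it equals $a$ by Corollary
\ref{c4.4}. It tends to $0$ as $|\xi|\to\infty$, because $q$ is compact. Since
$a\ge0$, for each $\eps>0$ the inequality $q_{2^{-l}\xi}\le a+\eps|\cdot|^2$
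holds for all but at most $C_\eps$ values of $l$, uniformly in $\xi$. This
proves (\ref{4.8}).

Fix $n$ with $\eta_n<\eta$, and suppose that the proposition fails along a
sequence with $\delta_i\to0$. We may assume that $A_i/\delta_i$ converges
weakly to $S$, where $\|S\|_2\le1$. Apply Proposition \ref{p4.3} to the
rescaled restrictions of $f_i$ to small discs. It shows that for $r=2^{-l}$ and
$y\in D_4$, the functions $e_r(f_i(y))/\delta_i^2$ converge boundedly to
$q(S(y+r\cdot))$. Since $a$ is positive, we also have
$$\liminf\delta_i^{-2}\int\varpi(y_0,y)\,a(A_i)\,dy\ge\int\varpi_0\,a(S).$$
This contradicts (\ref{4.8}).
\end{proof}

\section{Thin layers}

From now on $\Omega_i$ is a sequence as in Theorem \ref{th1} or Theorem
\ref{th2}. We call $y\in\Sigma$ \emph{$s$-thin} if there is no ball
$B(x,s)\subset\Omega$ with $d_\Omega(x,y)<2s$. Let $T(s)$ be the set of
$s$-thin points, and put
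$$N(\Omega)=\sup_{s>0}s^{-2}|T(s)|.$$
This number is scale invariant. It is finite, since $T(s)$ is empty for small
$s$. In a flat limit, the boundary points of a layer of width $w$ are
eventually $s$-thin if $w<2s$, and they are not if $w>2s$. If energy
concentrates at $0$, this applies to the points outside $B(0,4s)$.

\begin{prop}\label{p5.1}
The numbers $N(\Omega_i)$ are bounded.
\end{prop}

\begin{proof}
Suppose that $N_i=N(\Omega_i)\to\infty$. Choose $s_i$ with
$|T(s_i)|\ge N_is_i^2/2$. The area of $\Sigma_i$ is fixed, so $s_i\to0$. Let
$s_*,c_*>0$ be such that $\sigma(w)\ge2c_*$ for $0<w\le2s_*$, and magnify
$\Omega_i$ by the factor $s_*/s_i$. By Corollary \ref{c4.4} and (\ref{4.5}),
the new domains satisfy
\begin{equation}\label{5.1}
\int_{\Sigma_i}e=O(1),\qquad|T(s_*)|\ge\tfrac12N_is_*^2,\qquad
|T(s)|\le N_is^2\quad\text{for all }s.
\end{equation}
For $0<\eta<1$ and large $R$ put
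$$W=\{y\in\Sigma_i:|T(\eta)\cap B(y,1)|\ge1\ \text{ or }\ E(y,R)>1/R\}.$$
By (\ref{5.1}) and (\ref{2.2}), $W$ can be covered by $C\eta^2N_i+C_R$ unit
balls. Since $\rho\ge0$ and $\int p(x,y)dy\le1$, it follows from (\ref{4.1})
and (\ref{2.3}) that
\begin{equation}\label{5.2}
|W|\le C\eta^2N_i+C_R,\qquad\int_W(b-b_0)\ge-C\eta^2N_i-C_R.
\end{equation}

We claim that if $R$ is large, depending on $\eta$, then every
$y\in\Sigma_i-W$ has the following properties:
\begin{enumerate}
\item $b(y)\ge b_0-\eta$;
\item $b(y)\ge b_0+c_*$ if $y\in T(s_*)$;
\item $|e(y)|\le CE(y,100)$ if $y\notin T(20)$.
\end{enumerate}
Otherwise take counterexamples with $R\to\infty$ and pass to a flat limit
centered at $y$. Let $w$ be the width of the layer bounded by the sheet through
$y$, and put $w=\infty$ if there is no such layer. Since $y\notin W$, we have
$w\ge2\eta$.

If $w=\infty$, then $b(y)\to b_0$ by (\ref{4.3}). If $w<\infty$, consider the
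maps $\Psi$ of the two sheets of the layer. They converge to isometries, and
the convergence is $C^1$ away from $z=0$. We interpolate between them with a
cut-off function in the middle third of the layer. This gives a parametrization
of a large part of the layer by a part of the flat slab, for which the
pulled-back metric tends uniformly to $\Id$. By Lemma \ref{l4.1} and
(\ref{4.2}) we get $b(y)\to b_0+\sigma(w)$. This proves (1). It also proves
(2), because $y\in T(s_*)$ forces $w\le2s_*$. If $y\notin T(20)$, then
$w\ge40$. So the chart of radius $10$ given by Lemma \ref{l3.1} is eventually
free, and (3) follows from (\ref{4.7}).

Put $Y=T(20)\cup T(s_*)\cup W$. Then $|Y|\le CN_i+C_R$. By (3), (\ref{2.3}) and
(\ref{5.1}), the integral of $e$ over $Y$ is bounded. Moreover
$\|\widetilde K\|_1$ is bounded, and so is $\|\widetilde H\|_2$ by Lemma
\ref{l4.2}. Hence
$$\int_Y(b-b_0)\le C+C|Y|^{1/2}.$$
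On the other hand, (1), (2) and (\ref{5.2}) give
$$\int_Y(b-b_0)\ge\bigl(\tfrac12c_*s_*^2-C\eta\bigr)N_i-C_R.$$
For small $\eta$ and large $i$ these inequalities are incompatible.
\end{proof}

Let $\mathcal F$ be the family of all domains obtained from the $\Omega_i$ by
dilations and rigid motions.

\begin{corollary}\label{c5.2}
\begin{enumerate}
\item A flat limit of domains in $\mathcal F$ has no layers. Away from $0$, the
domains converge to a set $\Omega_\infty$ which is $\R^3$ or a union of at most
two disjoint open half-spaces.
\item There exist $L\ge100$ and $\eps_1>0$ such that, for domains in
$\mathcal F$, the chart of radius $10r$ at $y$ given by Lemma \ref{l3.1} is
free whenever $E(y,Lr)\le\eps_1$.
\end{enumerate}
\end{corollary}

\begin{proof}
A layer of width $w$ would imply $|T(w+1)|\to\infty$, contrary to Proposition
\ref{p5.1}. Without layers there are at most two sheets, and if there are two,
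the region between them belongs to the complement. This proves (1). Statement
(2) follows from (1) by contradiction.
\end{proof}

The two half-spaces in (1) may have the same boundary plane. Even then they are
limits of pieces of the domains which are separated from each other away from
$0$.

Fix $Q$ so large that the annuli $Z_s=\{s\le|x|\le Qs\}$ satisfy
$|V\cap Z_Q|\ge3^6|V\cap Z_1|$ for every half-space $V$. This is possible,
because $|V\cap Z_Q|\ge cQ^6$ if $\overline V$ meets $Z_1$.

\begin{lem}\label{l5.3}
There exists $\lambda>0$ with the following property. If $\Omega\in\mathcal F$
has energy at most $\lambda$ in $\{\lambda s\le|x|\le s/\lambda\}$, then all
$u\in H^1(\Omega)$ satisfy
$$\|u\|_{L^6(\Omega\cap Z_s)}\le\tfrac12\|u\|_{L^6(\Omega\cap Z_{Qs})}
+\lambda^{-1}\|\nabla u\|_2.$$
\end{lem}

\begin{proof}
By scaling we may take $s=1$. If the claim fails, there is a flat limit and
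there are functions $u_i$ with $\|\nabla u_i\|_2\to0$, whose $L^6$-norms are $1$
on $Z_1$ and at most $2$ on $Z_Q$. We use the Sobolev--Poincar\'e inequality in
free charts and in interior balls. On the piece which converges to a given
component of $\Omega_\infty$, it shows that $u_i$ differs from a constant by a
function which tends to $0$ in $L^6$, locally away from $0$. If the closure of
the component meets $Z_1$, these constants are bounded. The choice of $Q$ now
gives $2^6\ge3^6$, which is absurd.
\end{proof}

\section{Proof of Theorems \ref{th1} and \ref{th2}}

Let $r_i$ be the largest number such that $\Sigma_i$ satisfies
$E(x,r_i)\le\eps_*$ for all $x\in\R^3$. The theorems are a consequence of the
following statement.

\begin{prop}\label{p6.1}
The numbers $r_i$ have a positive lower bound.
\end{prop}

Suppose that $r_i\to0$. Fix a small $\eta>0$, and let $n$ and $\delta_0$ be
given by Proposition \ref{p4.5}. Let $0<\eps\le\min(\eta^2,\eps_1,\eps_*)$ be
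so small that Lemma \ref{l3.1} yields $\delta\le\delta_0$ for energy at most
$\eps$. We pass to subsequences without mention.

We begin by separating the pieces where curvature concentrates. Under
magnification by $r_i^{-1}$, the coefficient $a_k$ is multiplied by
$r_i^{k-3}$. So by Proposition \ref{p2.2}, all derivatives of the second
fundamental forms of $\Sigma_i'=r_i^{-1}\Sigma_i$ are uniformly bounded. Choose
$x_i^1$ with $E(x_i^1,1)=\eps_*$ for $\Sigma_i'$. Suppose that
$x_i^1,\dots,x_i^\alpha$ have been chosen. If there are a radius $R$ and points
$x_i$ with $E(x_i,R)\ge\eps/2$ whose distances from all previous points tend to
infinity, put $x_i^{\alpha+1}=x_i$. By (\ref{2.2}) this process stops. We call
the points $x_i^\alpha$ the \emph{centers}.

By the curvature bounds and (\ref{2.3}), $\Sigma_i'-x_i^\alpha$ converges
locally smoothly to a complete immersed surface $\Sigma^\alpha$ with
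$\int|A|^2<\infty$. We claim that
\begin{equation}\label{6.1}
\beta\int_{\Sigma^\alpha}K\le0.
\end{equation}
In the Neumann case $\beta=0$. In the Dirichlet case the areas of all
components of $\Sigma_i'$ tend to infinity, so $\Sigma^\alpha$ has no compact
component. By White's theorem \cite{Wh}, a complete connected oriented surface
in $\R^3$ with $\int|A|^2<\infty$ satisfies $\int K\in4\pi\mathbb Z$. If it is
noncompact, then $\int K\le2\pi$ by the inequality of Cohn-Vossen and Huber
\cite{Hu}. This proves (\ref{6.1}).

For every fixed large $R$ and all large $i$, we have $E(x,LR)\le\eps$ whenever
$x$ has distance at least $2LR$ from the centers. For points which diverge from
all centers this follows from the construction. For the others it follows from
the finiteness of the energy of the $\Sigma^\alpha$. So we can choose
$R_i\to\infty$ so slowly that this property holds for $R=R_i$, that
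$r_iR_i\to0$, that the distances between the centers are at least $R_i^2$, and
that
\begin{equation}\label{6.2}
E(x_i^\alpha,R_i^2)\to\int_{\Sigma^\alpha}|A|^2.
\end{equation}

For the rest of the argument we replace $\Omega_i$ by $(r_iR_i)^{-1}\Omega_i$,
and rescale the centers accordingly. The new domains have the following
properties.
\begin{enumerate}
\item[(a)] $\theta(r)\to a_3$ as $i\to\infty$, for every fixed $r$.
\item[(b)] $E(y,L)\le\eps$ for all $y\in\Sigma_i$ outside
$Y_i=\Sigma_i\cap\bigcup_\alpha B(x_i^\alpha,2L)$.
\item[(c)] If $x_i^\alpha$ is taken as the origin, the measures $|A|^2dy$ and
$K\,dy$ converge locally to point masses at $0$, of sizes
$\int_{\Sigma^\alpha}|A|^2$ and $\int_{\Sigma^\alpha}K$.
\end{enumerate}
Here (a) follows from Corollary \ref{c4.4}. By (c), each center gives a flat
limit $\Omega_\infty$. Let $\rho_\infty$ be the function $\rho$ of
$\Omega_\infty$, formed separately on each component. The next lemma says that
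the pieces $\Sigma^\alpha$ are invisible at the present scale.

\begin{lem}\label{l6.2}
The functions $\rho_i$ of $\Omega_i$ are uniformly bounded. If a center is
taken as the origin, they converge pointwise to $\rho_\infty$ on
$\Omega_\infty-\{0\}$. The same holds after any fixed dilation.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{6.3}
\|u\|_{L^4(\Omega_i)}\le C\|u\|_{H^1(\Omega_i)}
\end{equation}
with $C$ independent of $i$. Away from fixed neighborhoods of the centers,
$\overline\Omega_i$ is covered with bounded overlap by interior balls and free
charts of a fixed radius. This follows from (b), (c) and Corollary \ref{c5.2}.
There the $L^4$- and $L^6$-norms of $u$ are bounded by $C\|u\|_{H^1}$.

Now let $0$ be a center. By (\ref{6.2}) there is a constant $R_0$ such that,
for large $i$, Lemma \ref{l5.3} applies to all $s\in[s_i,1]$, where
$s_i=R_0/R_i$. By iteration we get
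$$\|u\|_{L^6(\Omega_i\cap Z_s)}\le C\|u\|_{H^1},\qquad s_i\le s\le1.$$
Since $|A|\le CR_i$, the set $\overline\Omega_i\cap B(0,Qs_i)$ is covered by
boundedly many interior balls and free charts whose radius is a small fixed
multiple of $s_i$. The domain $\Omega_i$ is connected and is not contained in
$B(0,Qs_i)$. So each of these sets is joined to $Z_{s_i}$ by a chain of bounded
length, in which consecutive members overlap in a fixed fraction of their
volume. The Sobolev--Poincar\'e inequality gives the same $L^6$-bound on
$\Omega_i\cap B(0,s_i)$. Finally
$\|u\|_{L^4(Z_s)}^4\le Cs\|u\|^4_{L^6(Z_s)}$, and summation over $s=Q^ls_i$
proves (\ref{6.3}).

By \cite[Theorem 2.4.2]{Da}, (\ref{6.3}) implies that
$e^{-t(1+\Delta)}\colon L^2\to L^\infty$ has norm at most $C/t$. So
$(1+\Delta)^{-2}\colon L^2\to L^\infty$ is uniformly bounded, and hence so is
$\rho_i$.

To prove convergence, let $\phi\in L^2(\R^3)$ and
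$u_i=(1+\Delta_{\Omega_i})^{-1}\phi$. Extend $u_i$ and $\nabla u_i$ by zero. A
weak limit has the form $(u,\nabla u)$ with $u\in H^1(\Omega_\infty)$. In the
Dirichlet case the charts show that $u$ has zero boundary values. Consider
smooth functions on the closure of one component of $\Omega_\infty$ whose
support is compact and avoids $0$, and in the Dirichlet case also the boundary.
They span a dense subspace of the form domain, because a point has zero
capacity. Each of them, extended smoothly to $\R^3$ and restricted to the
corresponding piece of $\Omega_i$, is a test function on $\Omega_i$. Passing to
the limit in the weak equation, we get
$u=(1+\Delta_{\Omega_\infty})^{-1}\phi$. Since
$\|u_i\|_{H^1}^2=\langle\phi,u_i\rangle\to\|u\|_{H^1}^2$, the convergence is
strong.

It follows that $F(\Delta_{\Omega_i})\to F(\Delta_{\Omega_\infty})$ strongly.
By interior elliptic regularity, the kernels converge locally uniformly on
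$(\Omega_\infty-\{0\})^2$. The argument is not affected by a fixed dilation.
\end{proof}

Put $\chi_i(y)=\int_{Y_i}\varpi(y_0,y)\,dy_0$. Then $0\le\chi_i\le1$. We have
$\chi_i=1$ within distance $2L-3$ of the centers, and $\chi_i=0$ beyond
distance $2L+3$.

\begin{lem}\label{l6.3}
For every fixed $r\le1$ we have
$\limsup_{i\to\infty}\int_{\Sigma_i}\chi_ie_r\le0$.
\end{lem}

\begin{proof}
We consider one center, taken as the origin, and write out the case $r=1$. For
$r<1$ all kernels are rescaled, and the proof is the same. By (c) and
(\ref{2.3}), the integral of $|H|$ over any fixed ball tends to $0$. So
$\int\chi_i\widetilde H\to0$ by the $L^1$-bound for $k$. Next,
$\int\chi_i\widetilde K$ is the integral of $K$ against a function with values
in $[0,1]$ which equals $1$ near $0$. By (c) it tends to
$\int_{\Sigma^\alpha}K$. In view of (\ref{6.1}), it remains to show that
$\int\chi_i(b-b_0)\to0$.

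Let $\chi_\infty$ be the limit of $\chi_i$ on the boundary planes of
$\Omega_\infty$. By (\ref{2.3}) we have $\int\chi_i\to\int\chi_\infty$.
Moreover
$$\int\chi_ib=\int_{\Omega_i}\bigl(\rho_i-\Phi(0)\bigr)\widetilde\chi_i\,dx,
\qquad\widetilde\chi_i(x)=\int\chi_i(y)p(x,y)\,dy\in[0,1].$$
Define $\widetilde\chi_\infty$ in the same way on each half-space of
$\Omega_\infty$. Let $x\in\Omega_\infty-\{0\}$ satisfy
$\rho_\infty(x)\ne\Phi(0)$. If $|x|\le20$, then
$\widetilde\chi_i(x)=1=\widetilde\chi_\infty(x)$ for large $i$. If $|x|>20$,
then $\widetilde\chi_i(x)\to\widetilde\chi_\infty(x)$ by the convergence of the
charts. So Lemma \ref{l6.2} and dominated convergence give
$$\int\chi_ib\to\int_{\Omega_\infty}\bigl(\rho_\infty-\Phi(0)\bigr)
\widetilde\chi_\infty\,dx=b_0\int\chi_\infty,$$
as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p6.1}]
In this proof the constants $C$ are independent of $\eta$, $n$ and $\eps$. Fix
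$r\le1$ and consider the error term in (\ref{4.5}). The contribution of $Y_i$
tends to $0$, since $\int_{Y_i}|H|\to0$. By (b), (\ref{2.3}) and
Cauchy--Schwarz, the remaining part is at most $C\sqrt\eps\le C\eta$. We use
(a) and (\ref{2.1}), and average over $r=2^{-l}$, $n<l\le2n$. This gives
$$\int_{\Sigma_i}a(A)\le\int_{\Sigma_i}\bar e_n+C\eta+o(1).$$
By (b) and Corollary \ref{c5.2}, Proposition \ref{p4.5} applies at every
$y_0\in\Sigma_i-Y_i$, with $\delta^2=CE(y_0,100)$. We integrate over these
$y_0$. Since $\int_{\Sigma_i}\varpi(y_0,y)dy_0=1$, (\ref{2.3}) yields
$$\int_{\Sigma_i}(1-\chi_i)\bigl(\bar e_n-a(A)\bigr)\le C\eta.$$
Adding the two inequalities and using Lemma \ref{l6.3}, we obtain
$$\limsup_{i\to\infty}\int_{\Sigma_i}\chi_i\,a(A)\le C\eta.$$
But $a$ is positive definite and the first center carries energy at least
$\eps_*$. So the left hand side is at least $c\eps_*$ with a universal $c>0$.
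For small $\eta$ this is a contradiction.
\end{proof}

We now return to the original domains and complete the proofs of Theorems
\ref{th1} and \ref{th2}. By Propositions \ref{p6.1} and \ref{p2.2}, all
derivatives of the second fundamental forms are uniformly bounded. Since the
area is fixed, the components of $\Sigma_i$ have bounded diameter. Either
$\Sigma_i$ is connected, or $\Omega_i$ is bounded and one component encloses
the others. So after translations all $\Sigma_i$ lie in a fixed ball.

By Corollary \ref{c5.2} there are free charts of a fixed radius at all boundary
points. Together with the curvature bound, this gives $c>0$ such that every
point of $\Sigma_i$ is touched by a ball of radius $2c$ contained in
$\Omega_i$. Put
$$\Omega_i^c=\{x\in\Omega_i:\dist(x,\Sigma_i)>c\}.$$
The boundary of $\Omega_i^c$ has an embedded tubular neighborhood of radius
$c$, and all derivatives of its curvature are bounded. By the Arzel\`a--Ascoli
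theorem, a subsequence of the $\Omega_i^c$ converges smoothly to an embedded
domain. Now $\overline\Omega_i$ is obtained from $\Omega_i^c$ by attaching the
normal collar of width $c$, on which the normal exponential map is uniformly
nondegenerate. Hence the corresponding subsequence of the $\Omega_i$ converges
smoothly. This proves both theorems.

Finally, $\Omega_i$ is isotopic to $\Omega_i^c$, and along the subsequence the
$\Omega_i^c$ are isotopic to each other for large $i$. So no sequence as in the
theorems consists of pairwise nonisotopic domains. This proves Corollary
\ref{c1}.

\begin{thebibliography}{EHGK}
\bibitem[An]{An} M.T. Anderson, {\it Remarks on the compactness of isospectral
sets in low dimensions}, Duke Math. J. {\bf 63} (1991), 699--711.
\bibitem[BB]{BB} J.-M. Bismut, J.-B. Bost, {\it Fibr\'es d\'eterminants,
m\'etriques de Quillen et d\'eg\'en\'erescence des courbes}, Acta Math.
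{\bf 165} (1990), 1--103.
\bibitem[BG]{BG} T. Branson, P. Gilkey, {\it The asymptotics of the Laplacian
on a manifold with boundary}, Comm. Partial Differential Equations {\bf 15}
(1990), 245--272.
\bibitem[BPP]{BPP} R. Brooks, P. Perry, P. Petersen, {\it Compactness and
finiteness theorems for isospectral manifolds}, J. Reine Angew. Math.
{\bf 426} (1992), 67--89.
\bibitem[CY]{CY} S.-Y.A. Chang, P. Yang, {\it Isospectral conformal metrics on
3-manifolds}, J. Amer. Math. Soc. {\bf 3} (1990), 117--145.
\bibitem[Da]{Da} E.B. Davies, {\it Heat kernels and spectral theory}, Cambridge
Univ. Press, 1989.
\bibitem[EHGK]{EHGK} T. Emig, A. Hanke, R. Golestanian, M. Kardar, {\it Normal
and lateral Casimir forces between deformed plates}, Phys. Rev. A {\bf 67}
(2003), 022114.
\bibitem[Ha]{Ha} R. Hamilton, {\it Three-manifolds with positive Ricci
curvature}, J. Differential Geom. {\bf 17} (1982), 255--306.
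\bibitem[HZ]{HZ} A. Hassell, S. Zelditch, {\it Determinants of Laplacians in
exterior domains}, IMRN (1999), no. 18, 971--1004.
\bibitem[HZw]{HZw} A. Hassell, M. Zworski, {\it Resonant rigidity of $S^2$},
J. Funct. Anal. {\bf 169} (1999), 604--609.
\bibitem[He]{He} F. H\'elein, {\it Harmonic maps, conservation laws and moving
frames}, 2nd ed., Cambridge Univ. Press, 2002.
\bibitem[Hu]{Hu} A. Huber, {\it On subharmonic functions and differential
geometry in the large}, Comment. Math. Helv. {\bf 32} (1957), 13--72.
\bibitem[KS]{KS} E. Kuwert, R. Sch\"atzle, {\it The Willmore flow with small
initial energy}, J. Differential Geom. {\bf 57} (2001), 409--441.
\bibitem[LWZ]{LWZ} Y. Li, Y. Wu, J. Zhou, {\it Shortest closed geodesics on
three-dimensional isospectral manifolds}, Preprint 2026, arXiv:2609.28380.
\bibitem[Me1]{Me1} R.B. Melrose, {\it Isospectral sets of drumheads are compact
in $C^\infty$}, MSRI Preprint, 1983.
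\bibitem[Me2]{Me2} R.B. Melrose, {\it Scattering theory and the trace of the
wave group}, J. Funct. Anal. {\bf 45} (1982), 29--40.
\bibitem[MS]{MS} J. Michael, L. Simon, {\it Sobolev and mean-value inequalities
on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. {\bf 26} (1973),
361--379.
\bibitem[MM]{MM} J. M\"uller, W. M\"uller, {\it Regularized determinants of
Laplace-type operators, analytic surgery, and relative determinants}, Duke
Math. J. {\bf 133} (2006), 259--312.
\bibitem[MSv]{MSv} S. M\"uller, V. \v Sver\'ak, {\it On surfaces of finite
total curvature}, J. Differential Geom. {\bf 42} (1995), 229--258.
\bibitem[OPS1]{OPS1} B. Osgood, R. Phillips, P. Sarnak, {\it Compact
isospectral sets of surfaces}, J. Funct. Anal. {\bf 80} (1988), 212--234.
\bibitem[OPS2]{OPS2} B. Osgood, R. Phillips, P. Sarnak, {\it Moduli space,
heights and isospectral sets of plane domains}, Ann. of Math. {\bf 129} (1989),
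293--362.
\bibitem[Si]{Si} L. Simon, {\it Existence of surfaces minimizing the Willmore
functional}, Comm. Anal. Geom. {\bf 1} (1993), 281--326.
\bibitem[SZ]{SZ} J. Sj\"ostrand, M. Zworski, {\it Lower bounds on the number of
scattering poles II}, J. Funct. Anal. {\bf 123} (1994), 336--367.
\bibitem[SmZ]{SmZ} H. Smith, M. Zworski, {\it Heat traces and existence of
scattering resonances for bounded potentials}, Ann. Inst. Fourier {\bf 66}
(2016), 455--475.
\bibitem[To]{To} T. Toro, {\it Surfaces with generalized second fundamental
form in $L^2$ are Lipschitz manifolds}, J. Differential Geom. {\bf 39} (1994),
65--101.
\bibitem[Wh]{Wh} B. White, {\it Complete surfaces of finite total curvature},
J. Differential Geom. {\bf 26} (1987), 315--326.
\end{thebibliography}
\end{document}
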